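\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\bH}{\mathbb H}
\newcommand{\bX}{\mathbb X}
\newcommand{\bY}{\mathbb Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bb}{\mathbf b}
\newcommand{\bw}{\mathbf w}
\newcommand{\pa}{\partial}
\newcommand{\txi}{\tilde\xi}
\newcommand{\la}{\langle}
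\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Boltzmann shocks of arbitrary amplitude]{The Euler limit and multidimensional stability for spectrally stable Boltzmann shocks of arbitrary amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that spectral stability of hard-sphere Boltzmann shock profiles, at any Mach number, has two nonlinear consequences in three space dimensions. First, a smooth curved Euler shock front is a limit of nonnegative Boltzmann solutions as the Knudsen number tends to zero, on every compact time interval inside its interval of smoothness. Second, the planar profile is asymptotically stable in $\R^3$, with no shift and no condition on the mass of the perturbation. The spectral hypothesis only excludes eigenfunctions; the uniform bounds at low, glancing and high frequencies are proved. We check the hypotheses for weak shocks. At large amplitude, existence and spectral stability of the profile are assumed.
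\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns shock waves of the Boltzmann equation for hard spheres,
\begin{equation}\label{B}
\pa_tf+\xi\cdot\nabla_xf=\eps^{-1}Q(f,f),\qquad x=(x_1,y)\in\R\times\R^2,\quad \xi=(\xi_1,\txi)\in\R\times\R^2 .
\end{equation}
Here $\eps$ is the Knudsen number, $Q(f,g)=Q^+(f,g)-\frac12(f\nu_g+g\nu_f)$, $\nu_f=|\cdot|*f$, and
\[
Q^+(f,g)=\int_{\R^3}\int_{S^2}|\xi-\xi_*|f(\xi')g(\xi_*')\,d\sigma\,d\xi_*,\qquad
\xi',\xi_*'=\tfrac12(\xi+\xi_*)\pm\tfrac12|\xi-\xi_*|\sigma,
\]
with $d\sigma$ of total mass one. We write $L_fh=2Q(f,h)$ and $\Phi h=\int(1,\xi,|\xi|^2/2)h\,d\xi$. The space $\bH_s$ has norm $\|h\|_s=\|\la\xi\ra^sh\|_{L^2(\R^3)}$.

Pogan and Zumbrun \cite{PZ} obtain weak shock profiles of \eqref{B} from a center manifold. They describe this as a step toward a stability theory for kinetic shocks, in one and several dimensions, that would cover any amplitude at which a spectrally stable profile exists. We carry out the three-dimensional part of that program. We also prove the corresponding hydrodynamic limit for curved shocks.

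For a Mach number $m>1$, let $M_-^m$ be the Maxwellian with unit density and temperature and velocity $m\sqrt{5/3}\,e_1$. Let $M_+^m$ be the other Maxwellian with the same flux $\Phi\xi_1M$. We make two assumptions for $m$ in an open interval $I\subset(1,\infty)$.

\smallskip
\noindent{\bf Hypothesis (H1)} There is a nonnegative solution $F^m$ of
\[
\xi_1\pa_zF=Q(F,F),\qquad F(\pm\infty)=M_\pm^m .
\]
For every $s$, the limits are attained in $\bH_s$ and $m\mapsto F^m$ is continuous into $C_{\rm b}(\R,\bH_s)$.

\smallskip
\noindent{\bf Hypothesis (H2)} If $\re\lambda\ge0$, $\eta\in\R^2$, and $h\in\bigcap_sL^2(\R,\bH_s)$ solves
\begin{equation}\label{eig}
(\lambda+i\eta\cdot\txi+\xi_1\pa_z)h=L_{F^m}h,
\end{equation}
then
\begin{enumerate}
\item[(i)] $h=0$ when $(\lambda,\eta)\ne0$;
\item[(ii)] $h$ is a multiple of $\pa_zF^m$ when $(\lambda,\eta)=0$.
\end{enumerate}

These are the usual conditions of strong spectral stability and transversality, cf.\ \cite{Z1}.

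\subsection{Formal Euler limit}
Let $M_U$ be the Maxwellian with $\Phi M_U=U=(\varrho,\varrho u,\varrho(|u|^2+3\vartheta)/2)$. As $\eps\to0$ one expects $f\to M_U$, where $U$ solves the Euler equations of a monatomic gas,
\begin{equation}\label{Euler}
\pa_tU+\sum_j\pa_{x_j}\Phi(\xi_jM_U)=0 .
\end{equation}
The pressure is $\mathsf p=\varrho\vartheta$ and the sound speed is $c=\sqrt{5\vartheta/3}$. We denote the flux Jacobians by $A_j$.

\begin{definition}\label{d:front}
A \emph{shock front} on a compact time interval is a weak solution $U$ of \eqref{Euler} on $\R\times\T^2$, equal to $U^\pm$ for $\pm(x_1-\psi(t,y))>0$, with the following properties. The function $\psi$ is smooth. Each $U^\pm$ is a constant plus a function in $H^\infty$, with density and temperature bounded below. The gas crosses the front from the side $-$ to the side $+$, with upstream Mach number
\[
m(t,y)=\frac{u_1^--\psi_t-\tilde u^-\cdot\nabla\psi}{c^-\sqrt{1+|\nabla\psi|^2}}>1 .
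\]
\end{definition}

Such solutions were constructed by Majda \cite{Ma}. The period in $y$ is arbitrary. By the symmetries of $Q$, the profile $F^{m(t,y)}$ yields a profile $F(t,y;z)$ that joins the two traces of $M_U$ across the tangent plane to the front; see Section~\ref{s:coll}.

\subsection{Main results}
Set $\|h\|_{(\eps)}=\|h(\eps\,\cdot)\|_{H^2(\bH_s)}$, the norm being taken over one period. It dominates $\sup_x\|h(x)\|_s$.

\begin{theorem}\label{t:Euler}
Assume (H1), (H2). Let $U$ be a shock front on an interval containing $[0,T]$ in its interior, with $m(t,y)\in I$, and let $s$ be large. There are $C,\theta>0$ such that, for all small $\eps$, equation \eqref{B} has a solution $f^\eps\ge0$ on $[0,T]\times\R\times\T^2$ with
\begin{equation}\label{conv}
\begin{aligned}
\|f^\eps(t,x)-M_{U(t,x)}\|_s&\le C\big(\eps+e^{-\theta|x_1-\psi|/\eps}\big),\\
\big\|f^\eps(t,x)-F\big(t,y;(x_1-\psi^\eps)/\eps\big)\big\|_s&\le C\big(\eps+|x_1-\psi|\big)
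\end{aligned}
\end{equation}
at every point, where $\psi^\eps=\psi+O(\eps)$. For each $n\ge4$ and small $\eps$, every datum with $\|f_0-f^\eps(0)\|_{(\eps)}\le\eps^n$ generates a solution on $[0,T]$ with $\|f(t)-f^\eps(t)\|_{(\eps)}\le C\eps^{n-3/2}$.
\end{theorem}

No smallness is required of the jump, the curvature of the front, the variation of $U^\pm$, or $T$. The proof justifies the matched expansion to any order.

\begin{theorem}\label{t:stab}
Assume (H1), (H2). Let $F=F^m$ with $m\in I$, let $\eps=1$, and let $s$ be large. If
\[
\delta_0=\|h_0\|_{W^{1,1}(\R^3,\bH_s)}+\|h_0\|_{H^2(\R^3,\bH_s)}
\]
is small, then \eqref{B} has a global solution $F(x_1)+h$ with $h(0)=h_0$, and
\[
\sup_{t\ge0}\|h(t)\|^2_{H^2(\R^3,\bH_s)}+\int_0^\infty\|h(t)\|^2_{H^2(\R^3,\bH_{s+1/2})}\,dt\le C\delta_0^2,
\qquad \lim_{t\to\infty}\|h(t)\|_{H^2(\R^3,\bH_s)}=0 .
\]
The solution is nonnegative if $F+h_0$ is.
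\end{theorem}

To show that the hypotheses are not vacuous, we check them for the profiles of \cite{CN,MZ2,PZ}.

\begin{proposition}\label{p:weak}
There is $m_0>1$ such that (H1) and (H2) hold on $I=(1,m_0)$.
\end{proposition}

\subsection{Discussion and open problems}
The Euler limit of \eqref{B} for smooth flows goes back to Nishida and to Caflisch \cite{Ca}. The earlier results with shocks that we know concern planar flows. Yu \cite{Y1} treats piecewise smooth flows with weak shocks, and \cite{HWWY,CKK} treat small Riemann solutions; for flows of bounded variation see the recent preprint \cite{GD}. Time-asymptotic stability of weak Boltzmann profiles was proved in one dimension by Liu and Yu \cite{LY,Y2}, and in three dimensions by Deng and Xu \cite{DX}.

At arbitrary amplitude, the models for our theorems are finite systems. Theorem~\ref{t:Euler} is the kinetic counterpart of the theorem of Gu\`es, M\'etivier, Williams and Zumbrun on viscous shocks \cite{GMWZ1,GMWZ2}. For Theorem~\ref{t:stab}, see \cite{Z1} in the viscous case and \cite{MaZ,Kw,Z2} for relaxation systems. All of these assume spectral stability.

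Those proofs rest on writing the eigenvalue problem as an ODE and comparing it with its limits at $\pm\infty$. For \eqref{eig} this is obstructed by the degeneracy studied in \cite{PZ}: the coefficient of $\pa_z$ is not boundedly invertible. On a curved front, the velocities at which it vanishes also vary from point to point. Moreover $M_+\notin L^2(M_-^{-1}d\xi)$ once the temperature ratio reaches two, so the two end states cannot be treated in the upstream Gaussian space.

We work with polynomial weights and never divide by $\xi_1$. At low frequency we construct five functionals $\Pi=\Phi+O(|\lambda|+|\eta|)$ whose fluxes satisfy an exact $5\times5$ system at each end state. Since $\Phi$ annihilates every collision term, the profile perturbs this system only by $O(|\lambda|+|\eta|)$, however large its amplitude. Transversality shows that the five fluxes and the position of the front control the whole perturbation. The symmetrizer is therefore needed only for a finite matrix.

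Several ingredients are borrowed. The symmetrizer follows Kreiss \cite{Kr} and its viscous version \cite{MZ1}. The link between low frequencies and Majda's stability condition is due to Zumbrun and Serre \cite{ZS}. The front unknown and the expansion follow \cite{GW,GMWZ1}. The splittings in velocity are variants of those in \cite{Ca,GMM,DL}. The use of high-frequency bounds to recover derivatives parallels \cite{Z2}, and closing in time-integrated norms is an idea of Kreiss and Kreiss \cite{KK}.

We prove neither (H1) nor (H2) at large amplitude. For the Navier--Stokes equations the analogue of (H2) is supported by computations over a wide range of Mach numbers \cite{HLZ}. Deciding it for hard spheres is the main problem left by this paper. We also do not treat data that lack the kinetic layer at $t=0$.

\medskip
\noindent{\bf A glossary of notation:} We put $\bX=\bH_{s+1/2}$ and $\bY=\bH_{s-1/2}$. An unlabelled norm $\|\cdot\|$ of a function is the $L^2$ norm in the space and time variables present. It takes values in $\bX$ for unknowns, in $\bY$ for source terms, and in $\C^n$ for moments. Frequencies are $\zeta=(\lambda,\eta)$ with $\lambda=\mu+i\tau$, $\mu\ge0$. We set $\rho=|\zeta|$, $\hat\zeta=\zeta/\rho$, $\hat\mu=\mu/\rho$ and $Z=\lambda+i\eta\cdot\txi$. For a matrix, $\re$ denotes the Hermitian part. The smooth function $\chi$ equals $1$ on $(-\infty,1]$ and decreases to $0$ on $[2,\infty)$, and $\chi_\pm(z)=1-\chi(\pm z)$.

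\section{Linearized equations}

\subsection{The collision operator}\label{s:coll}

\begin{lemma}\label{l:Q}
Let $s\ge5$. Then
\begin{equation}\label{bil}
\|Q^+(f,g)\|_\bY+\|f\nu_g\|_\bY\le C\big(\|f\|_\bX\|g\|_s+\|f\|_s\|g\|_\bX\big).
\end{equation}
For $f\in\bX$, the map $h\mapsto f\nu_h$ is compact from $\bX$ to $\bY$, and the distance from $Q^+(f,\cdot)$ to the compact operators is at most $2\|f\|_{L^1}/s$.
\end{lemma}

\begin{proof}
We use the weak form
\[
\int Q^+(f,h)\la\xi\ra^{s-1/2}\varphi\,d\xi=\iiint|\xi-\xi_*|\la\xi'\ra^{s-1/2}h(\xi)f(\xi_*)\varphi(\xi')\,d\sigma\,d\xi\,d\xi_* .
\]
Let $t$ be the cosine of half the angle between $\sigma$ and $\xi-\xi_*$. Then $d\sigma$ is $2t\,dt$ times the azimuthal average, and $|\xi'-\xi_*|=t|\xi-\xi_*|$. For fixed $\xi_*$ and $t$, the $L^2$ norm of $\varphi(\xi')$ in $\xi$ and the azimuth is therefore $t^{-3/2}\|\varphi\|_{L^2}$. The kernel is at most $C(\la\xi\ra^{s+1/2}+\la\xi_*\ra^{s+1/2})$. Cauchy--Schwarz and symmetry give \eqref{bil} for $Q^+$. The loss term satisfies $|\nu_g|\le C\la\xi\ra\|g\|_s$, and $h\mapsto f\nu_h$ is Hilbert--Schmidt.

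For the last claim we may take $f\in C_c$. Then $\la\xi'\ra\le t|\xi|+C$. On functions supported in $|\xi|>R$, the norm of $Q^+(f,\cdot)$ is thus at most
\[
(1+C/R)\|f\|_{L^1}\int_0^1(t+C/R)^{s-1/2}\,2t^{-1/2}\,dt,
\]
which tends to $2\|f\|_{L^1}/s$. On functions supported in $|\xi|\le R$, Carleman's representation gives a compactly supported kernel of size $O(|\xi-\xi'|^{-1})$, which is Hilbert--Schmidt.
\end{proof}

Let $p=(U^-,b)$ with $b=(b_0,\tilde b)\in\R^3$, and put
\[
a=\xi_1-b_0-\tilde b\cdot\txi,\qquad A_b=A_1-b_0-\tilde b\cdot(A_2,A_3).
\]
On a front, $b=(\psi_t,\nabla\psi)$. Define $m(p)$ as in Definition~\ref{d:front}. Apply to $F^{m(p)}$ a Galilean shift, a rotation depending smoothly on $\tilde b$, and the scalings of density and velocity. This gives a solution $F=F(p;z)$ of $a\pa_zF=Q(F,F)$ with limits $M_\pm(p)$. The same change of variables takes
\[
P(\zeta)=Z+a\pa_z-L_F
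\]
to the operator of \eqref{eig}, up to a positive factor and conjugation by some $e^{ikz}$, $k\in\R$. The frequency undergoes an invertible real-linear map that preserves the sign of $\mu$. Hence (H2) applies to $P(\zeta)$.

From now on $p$ ranges over a compact neighborhood, in $\{m(p)\in I\}$, of the values that occur. Let $\cK$ consist of all $F(p;z)$ and $M_\pm(p)$, together with a compact set containing the Maxwellians that occur. The set $\cK$ is compact in every $\bH_s$, and its elements are nonnegative and nonzero. So $\nu_f\ge4\nu_0\la\xi\ra$ on $\cK$ for some $\nu_0>0$. Fix $s\ge5$ with $4\|f\|_{L^1}/s<\nu_0$ on $\cK$.

By Lemma~\ref{l:Q} and compactness, there are a small metric neighborhood $\cK'$ of $\cK$ in $\bX$ and finitely many moments $Nh=(\int he_j\,d\xi)_j$, with $e_j\in C_c^\infty$, such that for $f\in\cK'$
\begin{gather}
\nu_f\ge3\nu_0\la\xi\ra,\qquad \|2Q^+(f,h)\|_\bY+\|f\nu_h\|_\bY\le\nu_0\|h\|_\bX+\sqrt{\nu_0}\,|Nh|,\label{gain}\\
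\re(L_fh,h)_s\le-\nu_0\|h\|_\bX^2+|Nh|^2 .\label{diss}
\end{gather}
Choose $\cA=C\mathbf 1_{|\xi|\le R}$ with $(\cA h,h)_s\ge|Nh|^2$. Then $\cA-L_f$ is coercive. Its sum with $Z+a\pa_z$, or with any of the transport operators below, is invertible by the method of continuity, starting from $\la\xi\ra$ in place of $\cA-L_f$. One $\cA$ can be chosen for two values of $s$. Writing $h=(P(\zeta)+\cA)^{-1}\cA h$, we see that a null vector of $P(\zeta)$ in $L^2(\R,\bX)$ has all polynomial weights, as required in (H2).

\begin{lemma}\label{l:M}
Let $M\in\cK$ be a Maxwellian. Then $L_M:\bX\to\bY$ has range $\ker\Phi$, and its kernel consists of $M$ times the collision invariants. For $\mu\ge0$, $k\in\R^3$ and $(\lambda,k)\ne0$,
\[
\|(\lambda+ik\cdot\xi-L_M)^{-1}\|_{\bY\to\bX}\le C/\min(1,\mu+|\lambda|^2+|k|^2).
\]
\end{lemma}

\begin{proof}
We use the following classical facts \cite{Ka}, \cite[Chapter 3]{Gl}. The operator $\mathbf L_M=M^{-1/2}L_MM^{1/2}$ is self-adjoint and nonpositive on $L^2$, with five-dimensional kernel and a spectral gap. Moreover $\|e^{t(\mathbf L_M-ik\cdot\xi)}\|\le Ce^{-t\min(1,|k|^2)/C}$.

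Given $g$, let $h_1=(\lambda+ik\cdot\xi-L_M+\cA)^{-1}g$, and solve $(\lambda+ik\cdot\xi-L_M)h_2=\cA h_1$ in $M^{1/2}L^2\subset\bX$. Then $g\mapsto h_1+h_2$ is a right inverse. By \eqref{diss} the operator is Fredholm of index zero, so it is invertible. The resulting bound is $C/\min(1,\mu+|k|^2)$, and $C/\min(1,|\lambda|)$ when $k=0$. The latter persists for $|k|\ll\min(1,|\lambda|)$, and together they give the claim. When $(\lambda,k)=0$ and $\Phi g=0$, we have $\Phi\cA h_1=0$, so the construction still applies. This identifies the range, and then the kernel.
\end{proof}

\subsection{Inhomogeneous equations}\label{s:inh}
In this subsection $\cD=\pa_t+\xi\cdot\nabla_x$, and $y$ lies in $\R^2$ or in a torus of any size. For $f(t,x)\in\cK'$ let
\[
\cP_\mu=\mu+\cD-L_f,
\]
with domain $\{h\in L^2(\bX):\cD h\in L^2(\bY)\}$ and $t\in\R$. Inequality \eqref{diss} and the $L^2$ averaging lemma \cite{GLPS} give, uniformly in $\mu\ge0$,
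\begin{equation}\label{avg}
\mu\|h\|^2_{L^2(\bH_s)}+\|h\|^2\le C\big(\|\cP_\mu h\|^2+\|Nh\|^2\big),\qquad
\|Nh\|_{H^{1/2}}\le C\big(\|h\|+\|\cP_\mu h\|\big).
\end{equation}
By interpolation,
\begin{equation}\label{ell}
\|h\|\le C\big(\|\cP_\mu h\|+\|Nh\|_{H^{-1}}\big).
\end{equation}
The same inequalities hold on the line for $Z+a\pa_z-L_f$, with Sobolev norms defined by the multiplier $\la(\zeta,D_z)\ra$. Conjugation by a weight with small logarithmic gradient does not affect \eqref{ell}, because the commutator can be absorbed. On a time interval $J=[0,t_1]$ or $J=[0,\infty)$, set
\[
\tn h=\sup_J\|h(t)\|_{H^2_x(\bH_s)}+\|h\|_{L^2(J,H^2_x(\bX))}.
\]

\begin{lemma}\label{l:inh}
Suppose that $f$ has bounded derivatives in $(t,x)$.
\begin{enumerate}
\item[(i)] $\|h\|_{H^j}\le C_j(\|\cP_\mu h\|_{H^j}+\|h\|)$. Also $\|\varpi\pa_{x_1}h\|\le C(\|\varpi\pa_{x_1}\cP_\mu h\|+\|\varpi h\|)$ for weights $\varpi$ with small logarithmic gradient.
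\item[(ii)] Suppose that $\|h\|\le K(\mu)\|\cP_\mu h\|_{H^2}$ for $\mu>\mu_0\ge0$ and $h\in H^\infty$, with $K\ge1$ nonincreasing. Then for these $\mu$, $\cP_\mu$ has an inverse of norm at most $CK(\mu)$. If $g\in L^2(\bY)$ vanishes for $t<0$, then $e^{\mu t}\cP_\mu^{-1}e^{-\mu t}g$ is the solution of $\cP_0h=g$ with $h(0)=0$.
\item[(iii)] If $\cP_0h=g$ on $J$, then, with $C$ independent of $J$,
\[
\tn h\le C\big(\|h(0)\|_{H^2_x(\bH_s)}+\|g\|_{L^2(J,H^2_x(\bY))}+\|h\|_{L^2(J,L^2_x(\bX))}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Apply \eqref{ell} to difference quotients.

(ii) Let $\cP^\sharp=\cP_\mu+N^*\chi(|D_{t,x}|/R)N$, with the adjoint taken in $\bH_s$. In the energy estimate for $\cP^\sharp$, only the frequencies of $Nh$ above $R$ remain. By \eqref{avg}, $\|h\|\le C\|\cP^\sharp h\|$ for a fixed large $R$. Both $\cP^\sharp$ and $\cP_\mu$ are coercive, hence invertible, for large $\mu$. By continuity $\cP^\sharp$ is invertible for all $\mu\ge0$.

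Given $h$, let $h_1=(\cP^\sharp)^{-1}\cP_\mu h$. Then $\cP_\mu(h-h_1)$ has frequencies at most $2R$ and norm at most $C\|\cP_\mu h\|$. By (i), $h-h_1\in H^\infty$. Hence $\|h\|\le CK(\mu)\|\cP_\mu h\|$, and invertibility follows by continuity in $\mu$.

The function $e^{\mu t}\cP_\mu^{-1}e^{-\mu t}g$ extends holomorphically to complex $\mu$ and does not depend on $\im\mu$. So it is independent of $\mu$. Letting $\mu\to\infty$ shows that it vanishes for $t<0$. Uniqueness for the Cauchy problem follows from \eqref{diss}.

(iii) Use the energy estimate on $J$ for the $x$-derivatives of $h$. To apply the averaging lemma, extend $h$ beyond $J$ by solving $\pm\cD h+\la\xi\ra h=0$. The $L^2(\bX)$ norm of the extension is bounded by the $\bH_s$ norms at the endpoints. Now interpolate in $x$ as for \eqref{ell}.
\end{proof}

Initial data $h_0$ are converted to a source by subtracting
\begin{equation}\label{flat}
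h^\flat=e^{-\la\xi\ra t}h_0(x-\xi t,\xi),\qquad \tn{h^\flat}\le C\|h_0\|_{H^2(\bH_s)},\qquad -\cP_0h^\flat=(L_f+\la\xi\ra)h^\flat .
\end{equation}

\subsection{The steady equation and nonzero frequencies}

\begin{lemma}\label{l:flux}
Let $M\in\cK$ be a Maxwellian. Let $\Pi:\bY\to\C^n$ be bounded, with $\Pi a$ injective on $\ker L_M$. There is $\theta_0>0$ such that
\[
\|\varpi h\|\le C\big(\|\varpi(a\pa_z-L_f)h\|+\|\varpi\Pi ah\|\big)
\]
whenever $\sup_z\|f(z)-M\|_\bX\le\theta_0$, $|\varpi'|\le\theta_0\varpi$ and $e^{-\theta_0|z|}h\in L^2(\R,\bX)$.
\end{lemma}

\begin{proof}
For $k\in\R$ we have $\|h\|_\bX\le C(\|(ika-L_M)h\|_\bY+|\Pi ah|)$. At $k=0$ this holds because $(L_M,\Pi a)$ is injective with closed range. It follows for small $k$ by perturbation, and for other $k$ from Lemma~\ref{l:M}. Apply Plancherel's theorem to $\varpi h$ and absorb the terms with $\varpi'$ and $f-M$. To ensure finiteness, first use the weights $\min(\varpi,ne^{-\theta_0|z|})$ and let $n\to\infty$.
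\end{proof}

The lemma applies with $\Pi=\Phi$ at $M_\pm(p)$, uniformly in $p$, since $A_b$ is invertible there. We decrease $\theta_0$ so that these weights are also allowed in \eqref{ell}, and we put
\[
\theta=\theta_0/5,\qquad \omega_\alpha=e^{\alpha\la z\ra},\qquad \omega=\omega_{-\theta},\qquad F'=\pa_zF,\qquad \ell h=\iint hF'\,d\xi\,dz .
\]

\begin{lemma}\label{l:prof}
Under (H1), (H2) the following hold uniformly in $p$.
\begin{enumerate}
\item[(i)] $W=F-\chi_+M_+-\chi_-M_-$ satisfies $\omega_{5\theta}W\in H^\infty(\R,\bX)$, and each $F(z)$ is positive a.e.
\item[(ii)] If $|\alpha|\le4\theta$ and $\omega_\alpha h\in L^2$, then
\begin{equation}\label{steady}
\|\omega_\alpha h\|\le C\big(\|\omega_\alpha P(0)h\|+\|\omega_\alpha\Phi ah\|+|\ell h|\big).
\end{equation}
\item[(iii)] For each $\rho_0>0$, $\|h\|\le C(\rho_0)\|P(\zeta)h\|$ when $\mu\ge0$ and $\rho\ge\rho_0$.
\item[(iv)] Translate the profiles so that $\iint W\,d\xi\,dz=0$. Then $p\mapsto\omega_{4\theta}W$ is smooth into $H^\infty(\R,\bX)$.
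\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $h=F-M_\pm$ solves $a\pa_zh=L_{(F+M_\pm)/2}h$, and $\Phi ah=0$. Lemma~\ref{l:flux}, applied to $\chi_\pm(z/R)h$ with $R$ large, gives $\omega_{5\theta}W\in L^2$. Derivatives follow from the weighted form of \eqref{ell}, applied to difference quotients. For a.e.\ $\xi$, the function $F(\cdot,\xi)$ has positive limits at both ends and satisfies $a\pa_zF+\nu_FF\ge0$. Hence it is positive.

(ii) Split $h$ with the cutoffs $\chi_\pm(z/R)$. Use Lemma~\ref{l:flux} on the outer pieces and \eqref{avg} on the middle piece. For large $R$ the commutators are absorbed. We obtain \eqref{steady} with $C_R\|Nh\|_{L^2(-2R,2R)}$ in place of $|\ell h|$, and this term is compact by \eqref{avg}. If \eqref{steady} failed, a weak limit would give $h\ne0$ with $\omega_{-4\theta}h\in L^2$, $P(0)h=0$, $\Phi ah=0$ and $\ell h=0$. Lemma~\ref{l:flux} puts $h$ in $L^2$, which contradicts (H2)(ii).

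(iii) For large $\rho$ this is \eqref{ell}. On a compact set of nonzero frequencies, argue as in (ii), using Lemma~\ref{l:M} on the outer pieces and (H2)(i).

(iv) The normalization is possible, and continuous in $p$, because $\iint F'=\varrho_+-\varrho_-\ne0$. For $\alpha>0$ the flux term in \eqref{steady} can be dropped, since $\pa_z\Phi ah=\Phi P(0)h$. Also $\ell h$ can then be replaced by $\iint h$. If $F_1$ is the profile for a nearby parameter $p_1$, then
\[
(a\pa_z-L_{(F+F_1)/2})(F-F_1)=(a_1-a)F_1' .
\]
Substitute $F=W+\sum\chi_\pm M_\pm$ and use $Q(M,M)=0$. The resulting equation for $W-W_1$ has a source of size $O(|p-p_1|)$ in $\omega_{-4\theta}H^j$ for every $j$. By \eqref{steady} and \eqref{ell}, $W-W_1$ obeys the same bound. Hence the difference quotients in $p$ converge to the solution of the differentiated equation. Induction gives the higher derivatives.
\end{proof}

\section{Slow modes and symmetrizers}

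\subsection{Reduction to five fluxes}\label{s:red}

\begin{lemma}\label{l:red}
Let $M$ be a Maxwellian at which $A_b$ is invertible. For small $\zeta$ there are $\Pi:\bY\to\C^5$ and $H\in\C^{5\times5}$, smooth in $(M,b,\zeta)$, such that
\begin{gather}
\Pi(Z-L_M)+H\Pi a=0,\label{Pi}\\
\Pi=\Phi+O(\rho),\qquad H=H_1+O(\rho^2),\qquad H_1=-\big(\lambda+i\eta\cdot(A_2,A_3)\big)A_b^{-1}.\notag
\end{gather}
There is a smooth invertible Hermitian matrix $G$ such that, for $\mu\ge0$, $\rho>0$ and $k\in\R$,
\begin{equation}\label{Hb}
\re(G^{-1}H)\le-\mu/C,\qquad \|(ik-H)^{-1}\|\le C/(\mu+\rho^2).
\end{equation}
If all eigenvalues of $A_b$ are positive, then $G>0$.
\end{lemma}

\begin{proof}
Seek $\Pi=\Phi+\Psi$ with $\Psi=0$ on $\ker L_M$. At $\zeta=0$ the linearization of \eqref{Pi} is $(\Psi,H)\mapsto-\Psi L_M+H\Phi a$. This is an isomorphism by Lemma~\ref{l:M}: restriction to $\ker L_M$ determines $H$, and then $\Psi$ is determined on $\ker\Phi$. The Implicit Function Theorem gives $\Pi$ and $H$. Restricting \eqref{Pi} to $\ker L_M$ gives $H_1$.

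The rows of $\Pi$ are functions $\pi_j\in\bH_{1/2-s}$. Define $\Pi^\dagger\mathsf c=M\sum\bar\pi_j\mathsf c_j$ and $G=\Pi a\Pi^\dagger$. By \eqref{Pi},
\[
\re\,\mathsf c^*HG\mathsf c=-\re\big((Z-L_M)\Pi^\dagger\mathsf c,\Pi^\dagger\mathsf c\big)_{L^2(M^{-1})}\le-\mu|\mathsf c|^2/C .
\]
At $\zeta=0$ we have $G=A_b\Phi\Phi^\dagger$ with $\Phi\Phi^\dagger>0$. This proves the claims about $G$. Finally, $(ik-H)\Pi a=\Pi(Z+ika-L_M)$ and $\Pi$ is onto. So Lemma~\ref{l:M} gives the resolvent bound.
\end{proof}

We write $\Pi^\pm,H^\pm,G^\pm$ when $M$ is near $M_\pm(p)$. The matrix $\check H=H/\rho$ is smooth in $(M,b,\hat\zeta,\rho)$ up to $\rho=0$.

\subsection{The inviscid stability condition}
Work in the frame $b=0$, with downstream velocity $ue_1$ and sound speed $c$, and put $\beta=c^2-u^2>0$. The eigenvalues of $H_1^+$ are $-\lambda/u$, which is triple, and the roots
\begin{equation}\label{roots}
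\kappa_\pm=(u\lambda\pm c\Delta)/\beta,\qquad \Delta^2=\lambda^2+\beta|\eta|^2,
\end{equation}
of $(\lambda+u\kappa)^2=c^2(\kappa^2-|\eta|^2)$. We take $\re\Delta>0$ for $\mu>0$ and extend by continuity. Then $\re\kappa_+>0$ for $\mu>0$, and $\re(\Delta\bar\lambda)\ge0$. Also $\kappa_+\ne-\lambda/u$ for $\zeta\ne0$, since equality would make $\kappa_+$ imaginary with $\kappa_+^2=|\eta|^2$. Thus $\kappa_+$ is simple except at the \emph{glancing} points $\Delta=0$. Put
\[
\bb(\zeta)=\Phi Z(M_+-M_-).
\]
The next lemma is Majda's uniform stability condition for the monatomic gas.

\begin{lemma}\label{l:Lop}
If $\mu\ge0$, $\zeta\ne0$ and $l$ is a left eigenvector of $H_1^+$ for $\kappa_+$, then $l\,\bb(\zeta)\ne0$.
\end{lemma}

\begin{proof}
At a glancing point the eigenspace is still one-dimensional, because the acoustic eigenvalues of the Euler symbol are simple. On an increment $(R,\mathbf m,E)$ of the conserved variables, $l$ is a multiple of
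\[
\tfrac23(\lambda+u\kappa_+)\big(E-u\mathbf m_1+\tfrac12u^2R\big)-c^2(\kappa_+,i\eta)\cdot(\mathbf m-uRe_1).
\]
The Rankine--Hugoniot relations give $[\mathsf p]=uu_-[\varrho]$ and $\bb=(\lambda[\varrho],(0,i\eta[\mathsf p]),\lambda[\mathsf p])$. Using \eqref{roots},
\[
\frac{\beta\,l\bb}{cu[\varrho]}=\frac c3(4u-u_-)\lambda^2+\Big(c^2+\frac u3(2u_-+u)\Big)\lambda\Delta+cu_-\Delta^2 .
\]
The compression ratio $u_-/u$ is less than $4$, so all three coefficients are positive. If $\lambda=0$ then $\Delta\ne0$ and we are done. Otherwise a zero would require $\re(\Delta/\lambda)<0$, which is false.
\end{proof}

\subsection{Construction of the symmetrizer}

\begin{lemma}\label{l:S}
There are $\rho_1>0$ and smooth Hermitian matrices $S^\pm(p,M,\hat\zeta,\rho)$, defined for $M$ near $M_\pm(p)$, $\hat\mu\ge0$ and $0\le\rho\le\rho_1$, such that
\begin{equation}\label{S1}
\pm\re(S^\pm\check H^\pm)\ge\hat\mu,
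\end{equation}
and such that at $M=M_\pm(p)$, for all $w^\pm\in\C^5$ and $\varphi\in\C$,
\begin{equation}\label{S2}
\sum_\pm\la S^\pm w^\pm,w^\pm\ra+C|w^+-w^-+\varphi\bb(\hat\zeta)|^2\ge C^{-1}\big(|w^+|^2+|w^-|^2+|\varphi|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to find $S^\sharp$ with
\begin{equation}\label{Ss}
\re(S^\sharp\check H^+)\ge0,\qquad \la S^\sharp\bb(\hat\zeta),\bb(\hat\zeta)\ra>0 .
\end{equation}
Indeed, take $S^+=K_1S^\sharp-K_0(G^+)^{-1}$ and $S^-=K_2(G^-)^{-1}$ with $1\ll K_0\ll K_1\ll K_2$. Then \eqref{S1} follows from \eqref{Hb}. Since $G^->0$, the sum in \eqref{S2} is positive definite on the subspace $w^+=w^--\varphi\bb$, which gives \eqref{S2}.

Conditions \eqref{Ss} are convex. By a partition of unity we may therefore work near one point with $\rho=0$. Let $d=\hat\mu+\rho$. By \eqref{Hb},
\begin{equation}\label{dres}
\|(ik-\check H^+)^{-1}\|\le C/d,\qquad k\in\R .
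\end{equation}

\emph{Case 1: $\kappa_+$ is simple.} Continue it to an eigenvalue $\check\kappa$ of $\check H^+$, with left eigenvector $l$. By \eqref{dres}, $\re\check\kappa$ does not vanish on the connected set $d>0$. It is positive where $\rho=0<\hat\mu$. So $\re\check\kappa\ge0$, and $S^\sharp=l^*l$ satisfies \eqref{Ss} by Lemma~\ref{l:Lop}.

\emph{Case 2: a glancing point.} The eigenvalue has a single Jordan block of size two. Choosing a cyclic vector, we get a smooth $2\times5$ matrix $\mathsf L$ of rank two with
\[
\mathsf L\check H^+=(\alpha+\mathsf J)\mathsf L,\qquad \mathsf J=\begin{pmatrix}0&1\\q&0\end{pmatrix}.
\]
At the base point $q=0$ and the second row of $\mathsf L$ is $l$. On $d=0$, formula \eqref{roots} shows that $\alpha$ is imaginary, and that $q$ is real and vanishes simply. Hence $\re\alpha=O(d)$ and $\im q=\hat\mu q_1+\rho q_2$ with smooth $q_1,q_2$.

For each small $(\hat\mu,\rho)$ there is a nearby point at which $\re q=0$. There \eqref{dres} with $k=\im\alpha$ gives $|(\re\alpha)^2-q|\ge d/C$, hence $|\im q|\ge d/2C$. It follows that $q_1q_2>0$ at the base point. So $\varsigma\im q\ge c_1d$ nearby, for a sign $\varsigma$ and some $c_1>0$. Set
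\[
\Sigma=\begin{pmatrix}-\re q&e\\ \bar e&1\end{pmatrix},\qquad e=Kd-i\varsigma\delta,\qquad S^\sharp=\mathsf L^*\Sigma\mathsf L .
\]
For small $\delta>0$, the second condition in \eqref{Ss} holds by Lemma~\ref{l:Lop}. The Hermitian part of $\Sigma\mathsf J$ has diagonal entries $Kd\re q+\delta\varsigma\im q$ and $Kd$, and off-diagonal entries $O(d)$. Where $|e|\le1$, the form $\re\Sigma(\alpha+\mathsf J)$ is therefore at least
\[
d\,\Big[\big(c_1\delta-(K+C)|q|\big)|w_1|^2-C|w_1||w_2|+(K-C)|w_2|^2\Big].
\]
This is nonnegative if we take $K$ large and then shrink the neighborhood.
\end{proof}

\subsection{Low-frequency estimates}\label{s:low}
Let $P(\zeta)h=g$ with $h\in L^2$ and $0<\rho\le\rho_0\ll\rho_1$. Write $h=v+\phi F'$ with $\ell v=0$. Since $P(0)F'=0$,
\[
P(\zeta)v+\phi ZF'=g .
\]
With $\Pi^\pm$ evaluated at $M_\pm(p)$, define
\[
w=w^\pm=\Pi^\pm av+\phi\,\Phi Z(F-M_\pm)\quad(\pm z>0),\qquad \cN_0=\|\omega v\|+\rho|\phi|,
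\]
and put $|w(0)|=|w^+(0)|+|w^-(0)|$.

\begin{lemma}\label{l:low}
If $\rho_0$ is small, then $w'=Hw+\Pi g+e$ on each half-line, with $\|\omega^{-1}e\|\le C\rho\cN_0$. Moreover
\begin{gather}
\cN_0\le C\big(|w(0)|+\rho|\phi|+\|g\|\big),\qquad \|v\|\le C\big(\|w\|+\rho|\phi|+\|g\|\big),\label{low1}\\
|w(0)|^2+\rho^2|\phi|^2+\mu\|w\|^2\le C\rho\big(\cN_0^2+\|g\|^2\big)+C\int|\Pi g||w|\,dz .\label{low2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{Pi} and $\Phi Q=0$, the equation for $w$ holds with
\begin{equation}\label{e}
e=(\Pi-\Phi)\big(L_{F-M_\pm}v-\phi ZF'\big)-\phi H\Phi Z(F-M_\pm).
\end{equation}
This gives the bound on $e$. The equation for $v$ bounds $av$ in $H^1((-1,1),\bY)$, so
\begin{equation}\label{jump}
w^+(0)-w^-(0)+\phi\bb(\zeta)=(\Pi^+-\Pi^-)av(0)=O(\rho)(\cN_0+\|g\|).
\end{equation}
Apply \eqref{steady} to $v$ with $\alpha=0$ and with $\alpha=-\theta$, and absorb the terms $Zv$ and $(\Pi-\Phi)av$. This gives the second inequality of \eqref{low1}, and also $\|\omega v\|\le C(\|\omega w\|+\rho|\phi|+\|g\|)$. The first inequality then follows from Hardy's inequality,
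\begin{equation}\label{Hardy}
\|\omega w\|\le C\big(|w(0)|+\|\omega w'\|\big)\le C\big(|w(0)|+\rho\cN_0+\|\Pi g\|\big).
\end{equation}
For \eqref{low2}, integrate $\pa_z\la S^\pm w,w\ra$ over the half-lines. Then use \eqref{S1}, \eqref{S2}, \eqref{jump} and $\|\omega w\|\le C\cN_0$.
\end{proof}

It follows that $\cN_0+\sqrt\mu\|v\|\le C\mu^{-1/2}\|g\|$. Together with Lemma~\ref{l:prof}(iii) and continuity in $\mu$, this shows that $P(\zeta)$ is invertible for $\mu>0$, with
\begin{equation}\label{inv}
\|P(\zeta)^{-1}\|\le C(1+\mu^{-3/2}).
\end{equation}

\begin{corollary}\label{c:solve}
Let $\theta\le\alpha\le4\theta$, $\omega_\alpha g\in L^2(\R,\bY)$ and $\int\Phi g\,dz=0$. Then $P(0)v=g$ has exactly one solution with $\omega_\alpha v\in L^2$ and $\ell v=0$. If $\omega_\alpha g\in H^\infty$ and $p$ depend smoothly on parameters, so does $\omega_\alpha v\in H^\infty$.
\end{corollary}

\begin{proof}
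Let $\mathsf R:\C^5\to\bX$ be a right inverse of $\Phi a$. Subtracting $P(0)\mathsf R\int_{-\infty}^z\Phi g$ from $g$, we may assume $\Phi g=0$. Then $\Pi g=O(\rho)g$.

Solve $P(\mu,0)h=g$ and let $\mu\downarrow0$. By \eqref{low1} and \eqref{low2}, $\cN_0$ stays bounded, while $w(0)$ and $\mu\phi$ tend to zero. By \eqref{Hardy}, $\omega w\to0$. A weak limit of $v$ thus satisfies $P(0)v=g$, $\Phi av=0$ and $\ell v=0$. It decays by Lemma~\ref{l:flux}. Uniqueness follows from \eqref{steady}, and regularity follows as in Lemma~\ref{l:prof}(iv).
\end{proof}

\section{Stability of planar profiles}

In this section $b=0$ and $F=F^m$. For $g(z,\xi)$, let $\|g\|_*$ be the $\bY$ norm of $\xi\mapsto\|g(\cdot,\xi)\|_{L^1\cap L^2}$.

\begin{lemma}\label{l:L1}
For $\mu>0$ and $\rho\le\rho_0$ we have $\|P(\zeta)^{-1}g\|\le K(\zeta)\|g\|_*$, where
\[
\sup_{\mu>0}\int_{\rho\le\rho_0}K(\zeta)^2\,d\tau\,d\eta<\infty .
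\]
\end{lemma}

\begin{proof}
Consider either end state, and use \eqref{roots} with $\beta<0$ upstream. Let
\[
d(k)=\min_{j=0,\pm1}\big|\lambda+iuk+ijc\sqrt{k^2+|\eta|^2}\big| .
\]
The Euler system is symmetrizable, so $\|(ik-H_1)^{-1}\|\le C/d(k)$. With $H-H_1=O(\rho^2)$ and \eqref{Hb}, this gives $\|(ik-H)^{-1}\|\le C/(d(k)+\rho^2)$. For $|k|\le C\rho$, each term with $j=\pm1$ is at least $|ik-\kappa_+||ik-\kappa_-|/C\rho$. Since $|\kappa_+-\kappa_-|\simeq|\Delta|$,
\[
\int_{|k|\le C\rho}\|(ik-H)^{-1}\|\,dk\le C\Gamma,\qquad
\Gamma=\log(1/\rho)\sum_{\text{end states}}\min\big(\rho/|\Delta|,\rho^{-1/2}\big).
\]
For larger $k$ we have $(ik-H)^{-1}-(ik+\rho)^{-1}=O(\rho/k^2)$. Hence the Green function $\mathcal G$ of $\pa_z-H$ on the line satisfies
\[
\|\mathcal G\|_{L^\infty}\le C\Gamma,\qquad \|\mathcal G\|_{L^2}^2\le C\rho^{-2}\Gamma .
\]

Extended by zero, $w^\pm$ is the convolution of $\mathcal G$ with $\mathbf 1_{\pm z>0}(\Pi g+e)\pm w^\pm(0)\delta_{z=0}$. This measure has mass at most $CB$, where $B=|w(0)|+\cN_0+\|g\|_*$. So $\|w\|_{L^\infty}\le C\Gamma B$. Lemma~\ref{l:low} now gives $B^2\le C\Gamma B\|g\|_*$, and therefore
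\[
\|h\|\le C\big(\|w\|+|\phi|+\|g\|\big)\le C\rho^{-1}\Gamma^{3/2}\|g\|_* .
\]

Finally, $|\Delta|^2\ge\rho D/C$, with $D=\big||\tau|-\sqrt\beta|\eta|\big|$ downstream and $D=|\tau|$ upstream. Bounding the minimum in $\Gamma$ by the geometric mean, we get
\[
\rho^{-2}\Gamma^3\le C\rho^{-2}\log^3(1/\rho)\sum D^{-3/4}.
\]
Since $\rho\ge|(\tau,\eta)|$, this is integrable near the origin of $\R^3$, uniformly in $\mu$.
\end{proof}

The following observation gives positivity in both theorems. We write $[f]_\pm=\max(\pm f,0)$.

\begin{lemma}\label{l:pos}
Let $\cD f=Q(f,f)+R$, with $f(t,x)$ uniformly and sufficiently close to $\cK$ in $\bX$. Suppose that $[f]_-$ is square integrable in $x$, locally uniformly in time. Then
\[
\frac d{dt}\|[f]_-\|^2_{L^2(\bH_s)}+\nu_0\|[f]_-\|^2_{L^2(\bX)}\le C\|R\|^2_{L^2(\bY)} .
\]
\end{lemma}

\begin{proof}
We have $\cD[f]_-+\nu_f[f]_-\le2Q^+([f]_+,[f]_-)+|R|$, and $[f]_+\in\cK'$. Use \eqref{gain}. Elements of the compact set $\cK$ are positive a.e. So the measure of $\{f<0\}$ within the supports of the $e_j$ is uniformly small. Hence $|N[f]_-|$ is a small multiple of $\|[f]_-\|_\bX$ and can be absorbed.
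\end{proof}

The solutions constructed below are close to $\cK$ in $\bH_s$. We apply the lemma to them with $s-1/2$ in place of $s$, taking $s$ large enough for this. It shows that nonnegative data give nonnegative solutions.

\begin{proof}[Proof of Theorem~\ref{t:stab}]
By \eqref{inv} and Lemma~\ref{l:inh}(ii), the solution of $\cP_0h=g$, $h(0)=0$, has Fourier--Laplace transform $P(\zeta)^{-1}\hat g(\zeta)$. Use Plancherel's theorem with Lemmas~\ref{l:L1} and \ref{l:prof}(iii), and let $\mu\downarrow0$. This gives
\[
\|h\|\le C\Big(\sup_\zeta\|\hat g(\zeta)\|_*+\|g\|\Big).
\]
For the source in \eqref{flat}, the right side is at most $C\delta_0$. This follows from Minkowski's inequality, the embedding $W^{1,1}(\R)\subset L^1\cap L^2$, and \eqref{bil} with $F$ dominated by $\sup_zF\in\bX$. For $g=Q(h_1,h_2)$,
\[
\|\hat g(\zeta)\|_*\le\iint\|g\|_{(L^1\cap L^2)(\R,\bY)}\,dy\,dt\le C\tn{h_1}\,\tn{h_2}.
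\]
Also, by \eqref{bil} and Sobolev's inequality,
\begin{equation}\label{alg}
\|Q(h_1,h_2)\|_{L^2(J,H^2(\bY))}\le C\tn{h_1}\,\tn{h_2}.
\end{equation}
By Lemma~\ref{l:inh}(iii), the solution of $\cP_0h=Q(h_1,h_2)$, $h(0)=h_0$, therefore satisfies
\[
\tn h\le C(\delta_0+\tn{h_1}\,\tn{h_2})
\]
on $[0,\infty)$. The Contraction Mapping Theorem gives the solution. The function $\|h(t)\|^2_{H^2(\bH_s)}$ and its derivative are integrable in $t$, so it tends to zero.
\end{proof}

\section{Approximate solutions}\label{s:app}

Let $U$ be as in Theorem~\ref{t:Euler}. We seek the kinetic front as $\psi^\eps=\sum_{j\le n}\eps^j\psi_j$ with $\psi_0=\psi$, and we put $r=x_1-\psi^\eps$ and $z=r/\eps$. From now on
\[
\cD=\eps(\pa_t+\xi\cdot\nabla_x)=\eps D_0+a^\eps\pa_z,\qquad D_0=\pa_t+\txi\cdot\nabla_y,\qquad a^\eps=\xi_1-D_0\psi^\eps ,
\]
where $D_0$ is taken at fixed $z$. This is the operator of Section~\ref{s:inh} in the stretched variables $(t,x)/\eps$. Let $M^\pm(t,y,r)$ be the Maxwellian of $U^\pm(t,\psi+r,y)$, and let $p(t,y)$ be the parameter of the front. Denote by $\cS$ the functions of $(t,y,z)$ whose product with $\omega_\alpha$ is in $H^\infty$ for all $\alpha<4\theta$.

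We use Majda's linear theorem \cite{Ma}, \cite[Chapter 12]{BS}. Suppose that a shock front satisfies the condition of Lemma~\ref{l:Lop}. Linearize \eqref{Euler} and the Rankine--Hugoniot relations with respect to $(U^\pm,\psi)$, in the variables $(t,y,r)$. For $H^\infty$ interior and boundary sources vanishing near the initial time, the linearized problem has an $H^\infty$ solution on the whole time interval.

\begin{proposition}\label{p:app}
For each $n\ge1$ there are, on a neighborhood of $[0,T]$, smooth $\psi_j$, $f_j^\pm\in H^\infty(\bX)$ and $W_j\in\cS$, $1\le j\le n$, with the following property. Let $f_0^\pm=M^\pm$, $W_0=W(p(t,y);z)$ and
\begin{equation}\label{fa}
f^a=\sum_{j=0}^n\eps^j\big(\chi_+(z)f_j^+(t,y,r)+\chi_-(z)f_j^-(t,y,r)+W_j(t,y,z)\big).
\end{equation}
Then $R=\cD f^a-Q(f^a,f^a)$ is $O(\eps^{n-1})$ in every space $H^k(\bY)$ of the stretched variables.
\end{proposition}

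\begin{proof}
Write $R=\chi_+R^++\chi_-R^-+R^0$, where $R^\pm$ is the residual of $\sum\eps^jf_j^\pm$. Every term of $R^0$ contains some $W_j$ or has compact support in $z$. Expand $R^\pm$ in powers of $\eps$ at fixed $r$, and $R^0$ at fixed $z$. The coefficients of $\eps^0$ vanish. The coefficients of $\eps^j$ have the form
\[
g_j^\pm-L_{M^\pm}f_j^\pm,\qquad P(0)W_j-g_j .
\]
Here $g_j^\pm\in H^\infty$ depends on terms of index less than $j$. The function $g_j\in\cS$ depends in addition on $f_j^\pm$ and $\psi_j$.

Suppose that the coefficients of order less than $j$ vanish and that $\Phi g_j^\pm=0$. For $j=1$ this is \eqref{Euler}. By Lemma~\ref{l:M}, the outer equation determines $f_j^\pm$ once $U_j^\pm=\Phi f_j^\pm$ is given. The next solvability condition $\Phi g_{j+1}^\pm=0$ reads
\[
\pa_tU_j+\sum_{i=2,3}\pa_{x_i}(A_iU_j)+\pa_r(A_bU_j)-\Phi\big((D_0\psi_j)\pa_rM^\pm\big)=\text{known terms}.
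\]
Collision terms do not contribute to $\Phi g_j$. So the condition $\int\Phi g_j\,dz=0$ reads
\[
[A_bU_j]-\Phi\big((D_0\psi_j)(M_+-M_-)\big)=\text{known terms}\qquad\text{at }r=0 .
\]
These two equations are the linearized shock problem. Multiply the known terms by a cutoff vanishing near the left end of the time interval, and apply Majda's theorem. This solves both equations on a slightly shorter interval. Corollary~\ref{c:solve} then gives $W_j$, which completes the induction.

By Taylor's formula, $R$ and its stretched derivatives are $O(\eps^{n+1})$ in $L^2(dt\,dx)$. The stretched measure costs a factor $\eps^{-2}$.
\end{proof}

We extend the coefficients to all $t\in\R$. Write $f^a=f^0+\eps f^1$, where
\[
f^0=F(p;z)+\sum_\pm\chi_\pm\big(M^\pm(t,y,r)-M_\pm(p)\big).
\]
Let $\varsigma(t)$ be smooth, equal to $t$ on $[0,T]$, constant near $\pm\infty$, and with values close to $[0,T]$. Evaluate $\psi^\eps$, $f^1$ and $M^\pm$ at time $\varsigma(t)$, and add $(\varsigma'(t)-1)\psi_t(\varsigma(t),y)e_1$ to both fluid velocities. This preserves the Rankine--Hugoniot relations and the Mach number. So the formula for $f^0$ defines $f=f^0+\eps f^1$ for all times, with $f=f^a$ on $[0,T]$.

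The function $f$ has bounded derivatives in $(t,y,z)$, and its distance to $\cK$ tends to zero with $\eps$. For $\pm z\ge0$,
\begin{equation}\label{f1}
f=M^\pm(t,y,r)+F-M_\pm(p)+O(\eps).
\end{equation}
Let $\cO$ denote any sum of a term $O(e^{-2\theta|z|})$ and a term that is $O(\sqrt\eps)$ in $L^2(dz)$, uniformly in $(t,y)$ and together with all derivatives. Then $\pa_zf^1$ and $\eps\chi_\pm\pa_rM^\pm$ are of type $\cO$. Using $P(0)F'=0$ and $L_{M^\pm}\pa_rM^\pm=0$, we find
\begin{equation}\label{f2}
\pa_zf=F'+\eps\sum_\pm\chi_\pm\pa_rM^\pm+\eps\cO,\qquad (\cD-L_f)\pa_zf=\eps\cO .
\end{equation}

\section{Stability of curved layers}

In this section all norms refer to the stretched variables, $\cP_\mu=\mu+\cD-L_f$, and $\mu=\eps\gamma$.

\begin{proposition}\label{p:lin}
There is $\gamma_0$ such that, for small $\eps$ and all $\gamma>\gamma_0$, the operator $\cP_\mu$ is invertible and $\|\cP_\mu^{-1}\|\le C(1+\mu^{-3/2})$.
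\end{proposition}

\subsection{Three preliminary estimates}
A symbol $\sigma(t,y,r,\zeta)$, with values in operators between Hilbert spaces, has order $j$ if $|\pa^\alpha_{t,y,r}\pa^\beta_{\tau,\eta}\sigma|\le C_{\alpha\beta}\rho^{j-|\beta|}$. Let
\[
\Op(\sigma)=\sigma(t,y,r,\mu+\eps\pa_t,\eps D_y),\qquad \Lambda=\Op(\rho),
\]
and write $Z$ also for $\mu+\eps D_0$. The symbols $\eps^{-j}\sigma(\cdot,\eps\zeta)$ are bounded in the classical class with large parameter $\gamma$. The calculus for that class \cite[Appendix C]{BS} gives the first estimate.

\begin{lemma}\label{l:calc}
Operators of order zero are bounded on $L^2$. In products and adjoints of total order $j$, one may compute on symbols, with an error $O(\gamma^{-1})$ if $j=0$ and $O(\eps)$ if $j=1$. If $\re\sigma\ge0$, then $\re\Op(\sigma)\ge0$ up to an error of the same size.
\end{lemma}

We extend the symbols of Section 3 to all $\zeta$ without changing them for $\rho\le\rho_1/2$. We cut off $\Pi-\Phi$, and in $\check H$ and $S$ we replace $\rho$ by a smooth function of $\rho$ with values in $[0,\rho_1]$, constant for large $\rho$. Then \eqref{S1} and \eqref{S2} persist. The symbols $\Pi$ and $S$ have order zero, while $\Pi-\Phi$ and $H=\rho\check H$ have order one.

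\begin{lemma}\label{l:far}
Let $M(t,x)\in\cK$ be a field of Maxwellians with bounded derivatives in $(t,x)$. If $\gamma$ is large and $\mu\le1$, then $\mu\|h\|\le C\|(\mu+\cD-L_M)h\|$.
\end{lemma}

\begin{proof}
Given $g$, put
\[
h_1=(\mu+\cD-L_M+\cA)^{-1}g,\qquad h_2=(\mu+\cD-\mathbf L_M)^{-1}M^{-1/2}\cA h_1 .
\]
Since $\mathbf L_M\le0$, we have $\|h_2\|_{L^2}\le C\|g\|/\mu$. Moreover
\[
(\mu+\cD-L_M)(h_1+M^{1/2}h_2)=g+(\cD M^{1/2})h_2 ,
\]
and the last term has norm at most $C\|g\|/\gamma$. A Neumann series gives a right inverse of norm at most $C(1+1/\mu)$ for all large $\gamma$. The operator is invertible for large $\mu$, hence for all these $\mu$ by continuity.
\end{proof}

\begin{lemma}\label{l:high}
Fix $\rho_0>0$. For small $\eps$, every $h\in H^\infty$ whose transform in $(t,y)$ is supported in $\rho\ge\rho_0$ satisfies $\|h\|_{H^1}\le C(\rho_0)\|\cP_\mu h\|_{H^1}$.
\end{lemma}

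\begin{proof}
Take a partition $\sum\varphi_j^2=1$ adapted to cubes of side $\eps^{-1/2}$ in the variables $(t/\eps,y/\eps,z)$. On each cube, $\nabla_{t,y}\psi^\eps$ is constant up to $o(1)$. Also $f$ is, up to $o(1)$, a fixed profile $F(p;z)$ or a fixed Maxwellian. By Lemmas~\ref{l:prof}(iii) and \ref{l:M}, the frozen operator $\cP^{(j)}$ satisfies
\[
\|\varphi_jh\|\le C(\rho_0)\big(\|\cP^{(j)}\varphi_jh\|+\|\chi(2\Lambda/\rho_0)\varphi_jh\|\big).
\]
The $\ell^2$-valued function $(\varphi_j)$ has gradient $O(\sqrt\eps)$, and $\chi(2\Lambda/\rho_0)h=0$. Summing squares gives
\[
\|h\|\le C(\rho_0)\|\cP_\mu h\|+o(1)\|h\|_{H^1}.
\]
Now use Lemma~\ref{l:inh}(i).
\end{proof}

\subsection{The linear estimate}

\begin{proof}[Proof of Proposition~\ref{p:lin}]
By Lemma~\ref{l:inh}(ii), it suffices to bound $\|h\|$ by $C(1+\mu^{-3/2})\|g\|_{H^2}$ when $h\in H^\infty$ and $g=\cP_\mu h$. We choose, in this order, a small $r_0$, a small $\rho_0$, a large $\gamma_0$, and a bound on $\eps$. For $\mu\ge\rho_0$, Lemma~\ref{l:high} applies. So let $\mu\le\rho_0$, and note that $\eps\le1/\gamma$.

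At each $(t,y)$ write $h=v+\phi\,\pa_zf$ with $\ell v=0$. This is possible by \eqref{f2}. Put
\[
\cN=\cN(v,\phi)=\|\omega v\|+\sqrt\mu\|v\|+\|\Lambda\phi\|,\qquad
\cR=C(\rho_0)\big(\mu^{-1/2}\|g\|_{H^2}+\gamma^{-1/2}\cN\big).
\]
The constant $C(\rho_0)$ may increase from line to line, and the other constants are independent of $\rho_0$. Call a source \emph{admissible} if it has the form $g_1+g_2$ with
\[
\|\omega^{-1}g_1\|+\mu^{-1/2}\|g_2\|\le\cR .
\]
We have $\eps\|\phi\|\le\cN/\gamma$, $\eps\|h\|\le C\cN/\gamma$ and $\eps\|v\|\le\sqrt\eps\,\cN$. Any source of norm $O(\sqrt\eps\,\cN)$ is admissible.

\emph{Step 1: the equation for $v$.} We have
\[
\cP_\mu v+(Z\phi)\pa_zf=g-\phi(\cD-L_f)\pa_zf .
\]
Lemma~\ref{l:inh}(i) and \eqref{f2} give
\begin{equation}\label{dz}
\|\omega\pa_zv\|+\sqrt\mu\|\pa_zv\|\le C\cN+\cR .
\end{equation}
In particular $(a^\eps-a)\pa_zv$ is admissible. By \eqref{f2} again,
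\begin{equation}\label{veq}
(Z+a\pa_z-L_f)v+(Z\phi)F'\quad\text{is admissible}.
\end{equation}

\emph{Step 2: high frequencies and the far region.} Let $\chi_1=\chi(\Lambda/\rho_0)$ and $\chi_2=\chi(|r|/r_0)$. The commutator of $\chi_1$ with a coefficient is $O(\eps/\rho_0)$. By Lemmas~\ref{l:high} and \ref{l:inh}(i),
\[
\|(1-\chi_1)h\|_{H^1}\le C(\rho_0)\big(\|g\|_{H^1}+\eps\|h\|_{H^2}\big)\le\cR .
\]
Since $\phi=\ell h/\ell\pa_zf$, it follows that $\cN((1-\chi_1)v,(1-\chi_1)\phi)\le\cR$.

On the support of $1-\chi_2$ we have $f=M^\pm+O(\eps)$, and $\omega$ and $F'$ are exponentially small. Extend $M^\pm$ from this region to the whole space and apply Lemma~\ref{l:far}. The commutator with $\chi_2$ is $O(\eps)v$, so $\cN((1-\chi_2)v,0)\le\cR$.

It remains to estimate $\tilde v=\chi_2\chi_1v$ and $\tilde\phi=\chi_1\phi$. By \eqref{dz} they again satisfy \eqref{veq}. Also $\|\ell\tilde v\|\le\cR$.

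\emph{Step 3: the fluxes.} Evaluate $\Pi^\pm,H^\pm,S^\pm$ at $M^\pm(t,y,r)$, which is allowed for small $r_0$. For $\pm z>0$ set
\[
w=\Op(\Pi^\pm a)\tilde v+\chi_2\Phi\big((Z\tilde\phi)(F-M_\pm(p))\big).
\]
Then $\|\omega w\|+\sqrt\mu\|w\|\le C\cN$. On $\tilde v$ and $\tilde\phi$, an operator of order one has norm $O(\rho_0)$.

Apply $\Op(\Pi^\pm)$ to \eqref{veq}. The constant part $\Phi$ produces no commutator, and $\Pi-\Phi$ has order one. By Lemma~\ref{l:calc} we may thus multiply symbols, at the cost of terms
\[
O(\eps)\big(\|v\|+\|\pa_zv\|+\|\Lambda\phi\|\big),
\]
which are admissible. The same is true of the $z$-derivatives of the symbols and of the remainder in \eqref{f1}. The computation leading to \eqref{e} now gives
\begin{equation}\label{weq}
\pa_zw=\Op(H^\pm)w+e+\text{admissible},\qquad \|\omega^{-1}e\|\le C\rho_0\cN .
\end{equation}
It also gives $\|\omega\pa_zw\|\le C\rho_0\cN+\cR$. Estimate \eqref{dz} controls the trace of $\tilde v$ at $z=0$, so
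\begin{equation}\label{wj}
\|w^+(0)-w^-(0)+\Op(\bb)\tilde\phi\|=\|\Op((\Pi^+-\Pi^-)a)\tilde v(0)\|\le C\rho_0\cN+\cR .
\end{equation}

\emph{Step 4: conclusion.} Integrate $\pa_z\re(\Op(S^\pm)w,w)$ over each half-line. By \eqref{weq}, \eqref{S1} and Lemma~\ref{l:calc},
\[
\sum_\pm\re\big(\Op(S^\pm)w^\pm(0),w^\pm(0)\big)+2\mu\|w\|^2\le C\eps\|w\|^2+(C\rho_0\cN+\cR)\cN .
\]
Apply Lemma~\ref{l:calc} to the form \eqref{S2}, with $\varphi=\Lambda\tilde\phi$, and use \eqref{wj}. For large $\gamma$ we obtain
\begin{equation}\label{main}
\|w(0)\|^2+\|\Lambda\tilde\phi\|^2+\mu\|w\|^2\le C\rho_0\cN^2+\cR(\cN+\cR).
\end{equation}

Next apply \eqref{steady} to $\tilde v$ at each $(t,y)$, with $\alpha=0$ and $\alpha=-\theta$, and integrate. On the support of $\chi_2$ we have $f-F=O(r_0+\eps)$. So the terms $L_{f-F}\tilde v$, $Z\tilde v$ and $\Op((\Pi-\Phi)a)\tilde v$ are absorbed. With Hardy's inequality as in \eqref{Hardy},
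\[
\cN(\tilde v,\tilde\phi)\le C\big(\|w(0)\|+\sqrt\mu\|w\|+\|\Lambda\tilde\phi\|+\rho_0\cN\big)+\cR .
\]
Together with \eqref{main} and Step 2, this gives $\cN^2\le C\rho_0\cN^2+\cR(\cN+\cR)$. For small $\rho_0$ and then large $\gamma_0$, we conclude that $\cN\le C\mu^{-1/2}\|g\|_{H^2}$. Finally $\|h\|\le C\cN/\mu$.
\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Theorem~\ref{t:Euler}]
Fix $\gamma>\gamma_0$. On the stretched interval $J=[0,T/\eps]$, the exponential weight in Lemma~\ref{l:inh}(ii) is at most $e^{\gamma T}$. By Proposition~\ref{p:lin}, Lemma~\ref{l:inh} and \eqref{flat}, solutions of $(\cD-L_{f^a})h=g$ satisfy
\[
\tn h\le C\eps^{-3/2}\big(\|h(0)\|_{(\eps)}+\|g\|_{L^2(J,H^2(\bY))}\big).
\]
The function $f^a+h$ solves \eqref{B} when $g=Q(h,h)-R$. Suppose that $h(0)$ and $R$ are $O(\eps^4)$. By \eqref{alg}, the Contraction Mapping Theorem gives a solution with $\tn h\le C\eps^{5/2}$. It depends on $h(0)$ with Lipschitz constant $C\eps^{-3/2}$. This yields \eqref{conv}, by \eqref{f1}, and also the last assertion of the theorem.

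It remains to find nonnegative data within $O(\eps^4)$ of $f^a(0)$. Take $n=19$ in Proposition~\ref{p:app}. The approximate solution is defined on $[-t_0,0]$ for some $t_0>0$, and the norm of its negative part at $-t_0$ is $O(\eps^{-3/2})$. Lemma~\ref{l:pos} gives
\[
\|[f^a(0)]_-\|_{L^2(\bH_s)}=O(\eps^{18}).
\]
Let $f^\eps(0)$ be the convolution of $[f^a(0)]_+=f^a(0)+[f^a(0)]_-$ with a nonnegative mollifier of stretched width $\eps^6$. The stretched gradient of $f^a(0)$ is $O(\eps^{-3/2})$ in $H^2(\bH_s)$. Hence
\[
\|f^\eps(0)-f^a(0)\|_{(\eps)}\le C\big(\eps^{6-3/2}+\eps^{18-12}\big).
\]
The resulting solution is nonnegative by Lemma~\ref{l:pos}.
\end{proof}

\section{Application to small-amplitude shocks}

We prove Proposition~\ref{p:weak}. The division into frequency regimes follows the viscous analysis of Freist\"uhler and Szmolyan \cite{FS}.

Let $b=0$, let $M_0$ be the sonic Maxwellian ($m=1$), and let $(\cdot,\cdot)$ be the scalar product of $L^2(M_0^{-1})$. Choose an orthonormal basis $r_1,\dots,r_5$ of $\ker L_{M_0}$ with $(\xi_1r_i,r_j)=c_i\delta_{ij}$, where $c_1=0$ and $c_i>0$ for $i\ge2$. We write $\Phi$ in the components $\Phi_i=(\cdot,r_i)$. Let $\lambda_1(M)=u_1-c$ be the slowest characteristic speed, and set $\delta=\lambda_1(M_-^m)$.

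By \cite{MZ2,PZ}, for small $\delta$ there is a continuous family of profiles, which are nonnegative by \cite{LY}. So (H1) holds. With $M(z)=M_{\Phi F(z)}$, the same papers give, in every $\bH_s$,
\begin{equation}\label{weak}
\begin{gathered}
F-M_0=O(\delta),\qquad F-M=O(\delta^2e^{-c_*\delta|z|}),\qquad \lambda_1(M)=\delta B(\delta z)+O(\delta^2),\\
F'=c_0\delta^2B'(\delta z)r_1+O(\delta^3e^{-c_*\delta|z|}).
\end{gathered}
\end{equation}
Here $c_*>0$, $c_0\ne0$, $B(x)=-\tanh(x/2\beta)$ and $\beta=-(L_{M_0}^{-1}\xi_1r_1,\xi_1r_1)>0$.

Suppose that (H2) fails along a sequence $\delta\to0$, with frequencies $\zeta$ and eigenfunctions $h$. By Lemma~\ref{l:M}, $\zeta\to0$. Put $\sigma=\delta+\rho$.

\subsection{Reduction at the sonic point}
The functional $\Phi_1\xi_1$ vanishes on $\ker L_{M_0}$. So there is $\pi\in\bY^*$ with $\pi L_{M_0}=-\beta^{-1}\Phi_1\xi_1$, and then $\pi\xi_1r_1=1$. Let $\Pi_0=(\Phi,\pi)$, and write vectors of $\C^6$ as $(J_1,\dots,J_5,u)$. Adding multiples of the $\Phi_i$ to $\pi$, we arrange that $\Pi_0\xi_1r_i=c_ie_i$ for $i\ge2$, and that $(\Pi_0\xi_1\Pi_0^\dagger)^{-1}$ is the form
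\begin{equation}\label{form}
2\re(J_1\bar u)+\sum_{i\ge2}|J_i|^2/c_i .
\end{equation}

Equation \eqref{Pi} holds at $(M_0,0)$ with $\Pi_0$ and the matrix $H_0$ whose only nonzero entry is $-1/\beta$, in position $(6,1)$. Since $\Pi_0\xi_1$ is injective on $\ker L_{M_0}$, the map $(\dot\pi,\mathsf h)\mapsto-\dot\pi L_{M_0}+\mathsf h\Pi_0\xi_1$ from $\bY^*\times\C^6$ to $\bX^*$ is onto. Restrict each row of $(\Pi-\Pi_0,H-H_0)$ to a fixed complement of its kernel. The linearization of \eqref{Pi} is then triangular and invertible. This gives smooth $\Pi(M,\zeta)$ and $H(M,\zeta)$ with six rows. By uniqueness, their first five rows at $\zeta=0$ are $\Phi$ and $0$. The proof of \eqref{Hb} applies without change.

Let $w=\Pi(M(z),\zeta)\xi_1h$. By Lemma~\ref{l:flux}, $w$ controls $h$ in $L^2$ with slowly varying weights. It solves $w'=Hw+e$, where $e=\Pi L_{F-M}h+(\pa_z\Pi)\xi_1h$. Thus $|e|\le C\delta^2e^{-c_*\delta|z|}\|h\|_\bX$, with an extra factor $\rho$ in the first five rows. The form $\mathfrak g=\la G^{-1}w,w\ra$ satisfies
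\begin{equation}\label{g}
\mathfrak g'+\mathfrak d\le C\delta^2e^{-c_*\delta|z|}\|h\|^2_\bX,\qquad \mathfrak d=-2\re\la G^{-1}Hw,w\ra\ge0 .
\end{equation}
The form $\mathfrak d$ differs from $2|J_1|^2/\beta$ by $O(\sigma)$. Cauchy--Schwarz against the first basis vector therefore gives $\mathfrak d\ge|J_1|^2/C-C\sigma^2|w|^2$.

Now rescale, with $i\ge2$:
\begin{gather*}
x=\sigma z,\qquad j=J_1/\sigma,\qquad q_i=J_i/\sqrt{c_i\sigma},\qquad \bw=(j,q,u),\\
\lambda_*=\lambda/\sigma^2,\qquad \eta_{*i}=(\eta\cdot\txi r_1,r_i)/\sqrt{c_i\sigma^3},\qquad \rho_*=|(\lambda_*,\eta_*)| .
\end{gather*}
Note that $|\eta_*|\simeq\sigma^{-3/2}|\eta|$, so $\rho/\sigma\le C\sqrt\sigma\rho_*$. To compute $H$, apply \eqref{Pi} to the $r_i$ at $M_0$, and at $\zeta=0$ to the equilibrium mode with speed $\lambda_1(M)$. With $\mathsf m=|\bw|+\|h\|_\bX$, the result is
\begin{equation}\label{ZK}
\begin{aligned}
\beta u_x&=\sigma^{-1}\lambda_1(M)u-j+O(\rho/\sigma+\sqrt\sigma)\mathsf m,\\
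(j,q)_x&=-(\lambda_*u+i\eta_*\cdot q,\ i\eta_*u)+O(\sqrt\sigma\rho_*)\mathsf m .
\end{aligned}
\end{equation}
We pass to subsequences freely, and write $(\hat\lambda,\hat\eta)$ for the limit of $(\lambda_*,\eta_*)/\rho_*$.

\subsection{The case in which $\rho_*$ stays away from zero}
Normalize $\sup_{x_0}\int_{x_0}^{x_0+1}|w|^2dx=1$. By \eqref{g}, $\mathfrak g\le C\sigma$ and $\int\mathfrak d\,dz\le C\sigma$. The second bound controls $j$ in $L^2$ on all unit intervals. The first bound, with \eqref{form}, then controls $q$. By \eqref{ZK}, $u$ is bounded in $H^1$ on unit intervals, and it carries the normalization. After translation we obtain a weak limit $\bw$ with $u\ne0$.

If $\rho_*\to\infty$, divide the second line of \eqref{ZK} by $\rho_*$. In the limit $\hat\eta u=0$ and $\hat\lambda u+i\hat\eta\cdot q=0$. So $u=0$, a contradiction.

Otherwise $\sigma/\delta\to1$. The limit is then a bounded solution of \eqref{ZK} without error terms, in which $\sigma^{-1}\lambda_1$ is replaced by a translate of $B$ or by $\pm1$. We still call this coefficient $B$. Put $V=i\eta_*\cdot q/|\eta_*|^2$, or $V=-j/\lambda_*$ if $\eta_*=0$. Then $V'=u$.

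At $\pm\infty$ the characteristic equation is $ik(\lambda_*+ikB+\beta k^2)+|\eta_*|^2=0$, without the factor $ik$ if $\eta_*=0$. It has no real root, so $(u,j,V)$ decays exponentially. The function $V_1=-j-\lambda_*V$ satisfies $V_1'=|\eta_*|^2V$, and
\[
\lambda_*V+BV'-\beta V''+V_1=0 .
\]
As in Goodman's argument \cite{Go}, multiply by $\bar V$ and integrate. Since $\re\int V_1\bar V=0$,
\[
\re\lambda_*\|V\|^2-\tfrac12\int B'|V|^2+\beta\|V'\|^2=0 .
\]
Hence $u=0$, again a contradiction.

\subsection{The case $\rho_*\to0$}
Write $h=v+\phi F'$, with $\phi$ chosen so that the $u$ component of $v$ vanishes at $x=0$. Let $\bw$ and $\mathsf m$ now refer to $v$, and put $\varphi=c_0\delta^2\rho_*\phi$. By \eqref{weak}, the second line of \eqref{ZK} acquires the source $-\varphi(\hat\lambda,i\hat\eta)B'$. Both lines acquire errors $o(1)|\varphi|e^{-c_*|x|/2}$.

Fix $0<\alpha\ll c_*$. Use Hardy's inequality for $(j,q)$. For $u$, use $u(0)=0$ and $xB(x)\le0$. We obtain
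\[
\|e^{-\alpha|x|}\mathsf m\|_{L^2}\le C\big(|j(0)|+|q(0)|+|\varphi|\big).
\]
If $\zeta=0$, then $\varphi=0$ and the fluxes $j,q$ vanish. So $v=0$, which is (H2)(ii). If $\zeta\ne0$, normalize $|j(0)|+|q(0)|+|\varphi|=1$. The limit solves
\[
\beta u'=Bu-j,\qquad (j,q)'=-\varphi(\hat\lambda,i\hat\eta)B' .
\]

Since $G_{11}=\lambda_1(M)+o(\sigma)$, the form $\mathfrak g/\sigma$ converges to $2\re(j\bar u)-B|u|^2+|q|^2$. Integrate \eqref{g}, with the new source included, from $-\infty$. This shows that the limit form is nonpositive at $x=-\infty$. There $u=j$ and $B=1$, so $j=q=0$. Hence
\[
(j,q)(+\infty)=2\varphi(\hat\lambda,i\hat\eta).
\]

At $M_+$ the matrix $H$ has no imaginary eigenvalue, by \eqref{Hb}. If all its eigenvalues were stable, \eqref{Hb} would give $G^{-1}\ge0$, contrary to \eqref{form}. So the rescaled matrix has a unit left eigenvector $l=(l_j,l_q,l_u)$ whose eigenvalue has positive real part. Variation of constants from $+\infty$ bounds $l\bw(x)$ by a fixed decaying exponential. In the limit, $l\bw(+\infty)=0$.

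The eigenvalue tends to zero, because the limit matrix has spectrum $\{0,-1/\beta\}$. The $u$ column then gives $l_u=O(\rho_*)$. Apply the eigenvector equation to the vectors annihilated by the $u$ row, for which $u=-j+o(1)$, and divide by $\rho_*$. In the limit, for some $\kappa\in\C$,
\[
\hat\lambda l_j+i\hat\eta\cdot l_q=\kappa l_j,\qquad -i\hat\eta\,l_j=\kappa l_q .
\]
Since $\re(HG)\le0$, the form $G$ is nonpositive on the eigenvector. In the limit this reads $|l_q|\le|l_j|$, so $l_j\ne0$. Also $\kappa\ne0$, since otherwise $\hat\eta=0$ and $\hat\lambda=0$. Thus $0=l\bw(+\infty)=2\varphi\kappa l_j$ forces $\varphi=0$, and then $j=q=0$. This contradicts the normalization and proves Proposition~\ref{p:weak}. \qed

\end{document}
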